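\documentclass[11pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\addtocounter{section}{-1}
\title{\textbf{\normalsize THE SIMPLE RANDOM WALK CONDITIONED ON DISCONNECTION}}
\author{Claude}
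\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We condition the simple random walk on $\Z^d$, $d\ge3$, to separate the blow-up $NK$ of a regular compact set $K$ from infinity, and describe the resulting law. The region that gets cut off stays within distance $o(N)$ of $NK$. On diffusive time intervals the walk is close in total variation to the tilted walk introduced by X.~Li. Near a point $Nz$, its trace converges to random interlacements at level $u_*h(z)^2$, where $h$ is the equilibrium potential of $K$. We also answer Li's question on the role of the dimension. The disconnection time is asymptotic to an explicit multiple of $N^d$ when $d\ge5$ and of $N^4\log N$ when $d=4$, whereas for $d=3$ it is of order $N^4$ and has a stable limit law. In every dimension the walk travels to distances of order $N^2$ before disconnection occurs, and on this scale its trace converges to the image of Brownian interlacements under inversion.
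\end{abstract}

\section{Introduction}

What does a simple random walk do when it is forced to cut a macroscopic body off from infinity? The price of disconnection is by now understood to exponential order. In this article we describe the conditioned walk itself, from the lattice scale up to the largest scale that it explores. We show that the tilted walk of \cite{Li} gives its actual behaviour, and we answer the question, raised in the closing remark of \cite{Li}, of whether dimensions three and four are special.

\medskip
Let us introduce the set-up; the remaining notation is in Section 1. Under $P_x$, the process $X$ is the continuous-time simple random walk on $\Z^d$, $d\ge3$, with jump rate one, started at $x$. The total time it spends at $y$ is $L_y$, and $\cV=\Z^d\setminus X_{[0,\infty)}$ is its vacant set. Throughout, $K\subset\R^d$ is a compact set with interior $\mathring K$ such that
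\begin{equation}\label{ass}
0\in\mathring K,\qquad \Cp(\mathring K)=\Cp(K),\qquad \R^d\setminus K\text{ is connected},
\end{equation}
where $\Cp$ is the Brownian capacity. We write $h(z)$ for the probability that Brownian motion started at $z$ enters $K$, and set
\begin{equation}
K_N=\{x\in\Z^d;\ d_\infty(x,NK)\le1\},\qquad D_N=\{K_N\overset{\cV}{\nleftrightarrow}\infty\},\qquad Q_N=P_0[\,\cdot\mid D_N].
\end{equation}
The second condition in (\ref{ass}) is the regularity assumption of \cite{NS,CN2}. The third costs nothing, since filling in the holes of $K$ does not change $D_N$. We denote by $\cC_N$ the union of $K_N$ and the components of $\cV$ that meet it, and by
\begin{equation}
\tau_N=\inf\{t\ge0;\ K_N\text{ is not connected to infinity in }\Z^d\setminus X_{[0,t]}\}
\end{equation}
the disconnection time. Thus $D_N=\{|\cC_N|<\infty\}=\{\tau_N<\infty\}$.

Let $u_*\in(0,\infty)$ be the critical level for the percolation of the vacant set of random interlacements \cite{Sz1}. Li \cite{Li} obtained a lower bound on $P_0[D_N]$ by tilting the walk with a mollified version of $h(\cdot/N)$; a short proof has recently appeared in \cite{Li2}. Upper bounds for disconnection from an enclosing box are due to Sznitman \cite{Sz3} and to Nitzschner and Sznitman \cite{NS}. Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST} proved that the critical levels appearing in these bounds all equal $u_*$. Hence, if $K\subset(-M,M)^d$,
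\begin{equation}\label{known}
\lim_{N\to\infty}\frac1{N^{d-2}}\log P_0\big[K_N\overset{\cV}{\nleftrightarrow}\partial_iB(0,MN)\big]=-\frac{u_*}d\Cp(K).
\end{equation}
Much less is known about the conditional measure. Chiarini and Nitzschner found the macroscopic profile under disconnection for the Gaussian free field \cite{CN1} and for random interlacements at a positive level \cite{CN2}. At the end of Section 4 of \cite{CN2} they ask whether the occupation density of the walk converges to $u_*h^2$, and explain why their estimates do not give this. Local comparisons with interlacements are available for tilted and confined walks \cite{Li,CN3,Bou}, but to our knowledge not for the walk conditioned on disconnection.

Our first result locates the region that gets cut off.

\begin{thm}\label{T1}
For every $\delta>0$ and all large $N$,
\begin{equation}
Q_N\big[\,d_\infty(x,NK)\le\delta N\text{ for all }x\in\cC_N\big]\ge1-e^{-N^{1/4}}.
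\end{equation}
\end{thm}

In particular, the ratio of $P_0[D_N]$ to the probability in (\ref{known}) tends to one. Next, let $h_N(x)$ be the probability that the walk started at $x$ enters $K_N$. The \emph{tilted walk} is the Markov chain that starts at $0$ and jumps from $x$ to a neighbour $y$ at rate $h_N(y)/(2d\,h_N(x))$. Its law is denoted by $\widetilde P_N$. It is the walk of \cite{Li}, without the mollifications.

\begin{thm}\label{T2}
For every $T>0$, the total variation distance between the laws of $(X_t)_{t\le TN^2}$ under $Q_N$ and under $\widetilde P_N$ tends to zero.
\end{thm}

The first part of the next theorem settles the question of \cite{CN2}. The second part shows that inside $K$ the conditioned walk produces \emph{critical} random interlacements.

\begin{thm}\label{T3}
{\rm(i)} If $f$ is continuous with compact support, or is the indicator function of a cube, then for every $\eps>0$,
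\begin{equation}
\limsup_{N\to\infty}\frac1{N^{d-2}}\log Q_N\Big[\,\Big|N^{-d}\sum_xf(x/N)L_x-u_*\int fh^2\,dz\Big|>\eps\Big]<0.
\end{equation}
{\rm(ii)} Let $x_N\in\Z^d$ with $x_N/N\to z\notin\partial K\cup\{0\}$, and let $F\subset\Z^d$ be finite. The law of $(L_{x_N+y})_{y\in F}$ under $Q_N$ converges in total variation to the law of the occupation times in $F$ of random interlacements at level $u_*h(z)^2$.
\end{thm}

It is observed in \cite{Li} that $h\in L^2(\R^d)$ only when $d\ge5$, and asked whether this is reflected in the path under $Q_N$. There turn out to be three regimes.

\begin{thm}\label{T4}
Under $Q_N$, as $N\to\infty$,
\begin{align}
\frac{\tau_N}{N^d}&\longrightarrow u_*\int h^2\,dz&&\text{in probability, if }d\ge5,\label{t5}\\
\frac{\tau_N}{N^4\log N}&\longrightarrow\frac{u_*\Cp(K)^2}{2\pi^2}&&\text{in probability, if }d=4,\label{t4}\\
\frac{\tau_N}{N^4}&\longrightarrow\frac{u_*^2\Cp(K)^4}{12\pi^2\,\mathsf Z^2}&&\text{in law, if }d=3,\label{t3}
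\end{align}
where $\mathsf Z$ is a standard normal variable.
\end{thm}

The extent of the path, in contrast, has the same order in all dimensions. Let $c_d|z|^{2-d}$ be the Green function of Brownian motion, and $\iota(z)=z/|z|^2$ the inversion. Brownian interlacements at level $\alpha$, introduced in \cite{Sz2}, form a random closed set $\mathcal I^\alpha_{\rm Br}\subset\R^d$ that avoids each compact set $A$ with probability $e^{-\alpha\Cp(A)}$.

\begin{thm}\label{T5}
Under $Q_N$, the set $N^{-2}X_{[0,\tau_N]}$ converges in law, for the Hausdorff distance, to
\begin{equation}
\{0\}\cup\iota(\mathcal I^\alpha_{\rm Br}),\qquad\text{where }\alpha=\frac{u_*}d\,c_d^2\Cp(K)^2.
\end{equation}
In particular, $Q_N[\sup_{t\le\tau_N}|X_t|\le rN^2]\to\exp(-\alpha r^{2-d}/c_d)$ for every $r>0$.
\end{thm}

We now comment on the proofs. Estimates of the type (\ref{known}) cannot exclude events whose cost is $e^{-o(N^{d-2})}$. A long thin tentacle attached to $\cC_N$ is such an event, and so is any change in the few excursions that determine the limits in (\ref{t3}) and Theorem \ref{T5}. The main task is therefore to prove Theorem \ref{T1}. It yields a spatial Markov property for $Q_N$ away from $N\partial K$, from which Theorems \ref{T3}(ii), \ref{T4} and \ref{T5} are derived.

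We first work on the exponential scale. The square root of the mean occupation time under a conditional measure has Dirichlet energy at most the entropy of that measure, as in the theory of Donsker and Varadhan \cite{DV}. We combine this with a coarse-graining into good and bad boxes in the spirit of \cite{Sz3}, which rests on the strong local uniqueness theorem of Goswami, Rodriguez and Shulzhenko \cite{GRS}. The entropy of the interface is controlled by passing to a sparse subset of comparable capacity, an idea of Asselah and Schapira \cite{AS}. A short integration by parts takes the place of the solidification estimates of \cite{NS}.

To go below the exponential scale we iterate. Suppose that the part of $\cC_N$ outside a neighbourhood of $NK$ has small perimeter. Then some cross-section of it can be sealed off at a small cost $e^{-t}$. This means that, outside a slightly larger neighbourhood, $Q_N$ differs from the free walk by a factor of at most $e^{t}$. The walk is then unable to build walls of capacity much larger than $t$ in that region, and this improves the bound on the perimeter. Each round halves $t$, and after $O(\log N)$ rounds no tentacle is left. Theorem \ref{T2} is proved separately, by regenerating the walk inside $K_N$ in the manner of \cite{Nu} and using Csisz\'ar's entropy argument \cite{Cs}.

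\medskip
The article has the following structure. Section 1 contains notation, the results that we quote, and three general lemmas. Section 2 deals with excursions and with the coarse-graining. In Section 3 we identify the occupation profile, and in Section 4 we prove Theorem \ref{T1}. The local limit and the convergence to the tilted walk are obtained in Section 5. Section 6 treats the long excursions and ends with some questions. Two estimates for the simple random walk are proved in the Appendix.

The letters $c,C$ stand for positive constants that may vary from line to line, whereas $C_0,C_1,\dots$ keep their values. Constants may depend on $d$ and $K$; further dependence is indicated where it occurs.

\section{Preliminaries}

In this section we fix notation and state the results from the literature on which we rely. We then prove three lemmas, concerning capacity, perimeter and entropy.

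We write $|\cdot|$ for the Euclidean norm and $B(x,r)=\{y\in\Z^d;\ |y-x|_\infty\le r\}$. Distances between sets and diameters refer to $|\cdot|_\infty$, and $\dd(x)=d_\infty(x,NK)$. The inner boundary of $F\subset\Z^d$ is $\partial_iF$, the entrance time in $F$ is $H_F$, and the exit time from $F$ is $T_F$. We denote by $g(x,y)=g(y-x)$ the Green function, by $G$ the corresponding operator, and by $g_U$ the Green function of the walk killed outside $U$. One has $g(x)\sim dc_d|x|^{2-d}$, with $c_3=1/(2\pi)$ and $c_4=1/(2\pi^2)$. A finite set $F$ has equilibrium measure $e_F$, capacity $\cp(F)$, and potential $h_F=Ge_F=P_\cdot[H_F<\infty]$. We refer to \cite{LL} for these notions and for the Harnack inequality, which we also use in the following form: a non-negative harmonic function $v$ on $B(x,R)$ satisfies $v(y)=v(x)(1+O(|y-x|/R))$ on $B(x,R/2)$.

Let $\Delta$ be the generator of $X$, let $\la f,f'\ra=\sum_xf(x)f'(x)$, and for $V\ge0$ let $|V|=\sum_xV(x)$. We orient the edges of $\Z^d$ arbitrarily and view $\nabla f$ as a function on edges. For such functions, $(\xi,\xi')=\frac1{2d}\sum_e\xi(e)\xi'(e)$, $\|\xi\|^2=(\xi,\xi)$ and $\|\xi\|_1=\sum_e|\xi(e)|$. The Dirichlet form is $\cE(f,f')=(\nabla f,\nabla f')$, and $\cE(f)=\cE(f,f)$. If $V\ge0$ is finitely supported, and $f$ has finite energy and tends to zero at infinity, then
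\begin{equation}\label{hardy}
\cE(GV,f)=\la V,f\ra,\qquad\la V,f^2\ra\le\|GV\|_\infty\,\cE(f).
\end{equation}
In particular $\cE(h_{F'}-h_F)=\cp(F')-\cp(F)$ for $F\subset F'$. The Sobolev inequality gives
\begin{equation}\label{vol}
|\{h_F\ge a\}|\le C(a)\cp(F)^{d/(d-2)},\qquad a>0.
\end{equation}
Khasminskii's lemma, followed by Jensen's inequality, gives for $0\le\lambda\|GV\|_\infty<1$ and any event $A$ of positive probability
\begin{equation}\label{kha}
E_x\big[e^{\lambda\la V,L\ra}\big]\le\frac1{1-\lambda\|GV\|_\infty},\qquad E_0\big[\la V,L\ra\mid A\big]\le2\|GV\|_\infty\log\frac2{P_0[A]}.
\end{equation}
By (\ref{ass}), $K$ can be squeezed between two finite unions of cubes of nearly equal capacities. The invariance principle then shows that, for every $\delta>0$,
\begin{equation}\label{conv}
\cp(K_N)\sim\kappa_N:=\frac1d\Cp(K)N^{d-2},\qquad\sup_{\dd(x)\ge\delta N}|h_N(x)-h(x/N)|\to0.
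\end{equation}
Since $\R^d\setminus K$ is connected, $\sup\{h(z);\ d_\infty(z,K)\ge\delta\}<1$.

\medskip
We use the following description of random interlacements \cite{Sz1}. For finite $F$, let $\nu_F$ be the image of $\sum_xe_F(x)P_x$ when the path is stopped at the end of its last visit to $F$. This measure has mass $\cp(F)$. It gives the weight
\begin{equation}\label{nu}
e_F(x_0)\,(2d)^{-m}\,e_F(x_m)
\end{equation}
to the sequence of visited sites $(x_0,\dots,x_m)$, and the holding times are i.i.d.\ exponential. We set $\bar\nu_F=\nu_F/\cp(F)$. The parts of the interlacement trajectories between their first and last visits to $F$ form, together with their labels, a Poisson process of intensity $\nu_F\otimes du$. Interlacements at level $u$ consist of the trajectories with label at most $u$. Their vacant set is $\cV^u$ and their law is $\mathbb P$.

We shall need two results from the literature. The first is Theorem 0.1 of \cite{Li} and its variant for boxes, stated just after it, combined with the equality $u_{**}=u_*$ of \cite{DGRST}.

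\begin{thm}[\cite{Li,DGRST}]\label{A}
One has $P_0[D_N]\ge e^{-(u_*+o(1))\kappa_N}$. Moreover, for large integers $r$,
\begin{equation}\label{box}
P_0\big[B(0,r)\overset{\cV}{\nleftrightarrow}\partial_iB(0,2r)\big]\ge e^{-Cr^{d-2}}.
\end{equation}
\end{thm}

The second combines Theorem 1.2(ii) of \cite{DGRST}, for (a), with Theorem 1.1 of \cite{GRS}, for (b).

\begin{thm}[\cite{DGRST,GRS}]\label{B}
Let $u<u_*$ and $r\ge1$. With $\mathbb P$-probability at least $1-C(u)e^{-r^c}$, the following holds simultaneously for all $v\in[0,u]$:
\begin{itemize}
\item[\rm(a)] $\cV^v\cap B(0,r)$ has a component of diameter at least $r/5$;
\item[\rm(b)] any two components of $\cV^v\cap B(0,r)$ of diameter at least $r/10$ are connected in $\cV^v\cap B(0,2r)$.
\end{itemize}
\end{thm}

Our first lemma is a version of the extraction principle of \cite{AS} in which almost no capacity is lost.

\begin{lem}\label{sparse}
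Let $\Phi\subset\Z^d$ be finite and $\theta>0$. There is a set $S\subset\Phi$ such that $\theta|S|\le\cp(S)$ and $\cp(S)\ge(1-\sqrt{g(0)\theta})\cp(\Phi)$.
\end{lem}

\begin{proof}
Let $S$ maximize $\cp(S)-\theta|S|$ among the subsets of $\Phi$. Comparison with the empty set gives the first claim. For $z\in\Phi$, by (\ref{hardy}) and maximality,
\[
(1-h_S(z))^2\le g(0)\,\cE(h_{S\cup\{z\}}-h_S)=g(0)\big(\cp(S\cup\{z\})-\cp(S)\big)\le g(0)\theta.
\]
The second claim follows, because $\cp(S)=\la e_S,h_\Phi\ra=\la e_\Phi,h_S\ra$.
\end{proof}

For finite $S\subset\Z^d$, let $\per(S)$ be the smallest possible number of boundary edges of a finite set containing $S$. Considering level sets, one sees that
\begin{equation}\label{coarea}
\per(S)\le\|\nabla f\|_1\quad\text{for every finitely supported }f\ge1_S.
\end{equation}
Part (i) of the next lemma is a lattice form of Gustin's boxing inequality \cite{Gu}.

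\begin{lem}\label{perim}
{\rm(i)} A finite set $S$ can be covered by boxes with integer radii $r_i\ge1$ such that $\sum_ir_i^{d-1}\le C\per(S)$. In particular $|S|\le C\per(S)^{d/(d-1)}$.

{\rm(ii)} Let $W,\Phi$ be finite and $\chi:\Z^d\to[0,1]$. Let $b$ be the number of sites of $\partial_iW\setminus\Phi$ at which $\chi>0$. Then
\begin{equation}
\per(W\cap\{\chi=1\})\le C\cp(\Phi)^{\frac{d-1}{d-2}}+2d\,b+\sum_{z,z'\in W,\ z\sim z'}|\chi(z)-\chi(z')|.
\end{equation}
\end{lem}

\begin{proof}
(i) Let $S'\supset S$ realize $\per(S)$. For $z\in S'$, take the smallest integer $r\ge1$ such that $S'$ occupies at most half of $B(z,r)$. By minimality it occupies a fraction at least $c$ of this box. By the isoperimetric inequality in a box, $B(z,r)$ contains at least $cr^{d-1}$ boundary edges of $S'$. Vitali's lemma provides a disjoint subfamily of these boxes which covers $S'$ once the radii are tripled.

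(ii) Let $f_0=(2h_\Phi-1)_+$. By (\ref{vol}) and the Cauchy--Schwarz inequality, $\|\nabla f_0\|_1\le C\cp(\Phi)^{(d-1)/(d-2)}$. We apply (\ref{coarea}) to $f=\max(f_0,\chi1_W)$. On edges inside $W$ we have $|\nabla f|\le|\nabla f_0|+|\nabla\chi|$. On every other edge $f=f_0$ at both ends, unless the edge contains one of the $b$ exceptional sites.
\end{proof}

To an event $A$ with $P_0[A]>0$ we attach the function
\begin{equation}
\varphi_A(x)=\big(E_0[L_x\mid A]^{1/2}-1/N\big)_+,\qquad x\in\Z^d.
\end{equation}
It is finitely supported, since $E_0[L_x\mid A]\le g(x)/P_0[A]$.

\begin{lem}\label{DV}
If $P_0[A]\ge e^{-N^{d-1}}$, then $\cE(\varphi_A)\le-\log P_0[A]+C\log N$.
\end{lem}

\begin{proof}
Let $f=\varphi_A+1/N$. The process $f(X_t)\exp(-\int_0^t(\Delta f/f)(X_{t'})\,dt')$ is a positive local martingale. Letting $t\to\infty$ gives $E_0[\exp\la-\Delta f/f,L\ra]\le Nf(0)$. By Jensen's inequality and (\ref{kha}),
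\[
\big\la-\Delta f/f,\ E_0[L\mid A]\big\ra\le-\log P_0[A]+\log(Nf(0))\le-\log P_0[A]+C\log N.
\]
Where $\varphi_A>0$ we have $E_0[L\mid A]=f^2$. Elsewhere $E_0[L\mid A]\le f^2$ and $-\Delta f\le0$. So the left-hand side is at least $\la-\Delta f,f\ra=\cE(\varphi_A)$.
\end{proof}

\section{Excursions and coarse-graining}

In this section we study the walk outside a set, given its behaviour inside that set. We then use this to define the coarse-grained picture of $\cC_N$ that is needed in Sections 3 and 4.

We begin with an estimate that separates the local and global factors in hitting probabilities. Its proof is in the Appendix.

\begin{lem}\label{ratio}
Let $F\subset B(x,r)$ for an integer $r\ge1$, let $R\ge Cr$ and $U\supset B(x,R)$. Let $v\ge0$ be harmonic in $B(x,R)$, and put $q(w)=v(w)-E_w[v(X_{H_F}),\,H_F<T_U]$. Then, for $w\in B(x,2r)$ and $a\in F$,
\begin{equation}
q(w)=v(x)(1-h_F(w))(1+O(r/R)),\qquad\frac1{2d}\sum_{w\sim a}q(w)=v(x)e_F(a)(1+O(r/R)).
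\end{equation}
\end{lem}

Let $\Gamma\subset\Z^d$ contain $0$, let $U=\Z^d\setminus\Gamma$, and assume that $\Gamma$ or $U$ is finite. The \emph{excursions} are the maximal pieces of the path spent in $U$. The $i$-th one starts at a site $w_i$ adjacent to $\Gamma$, and re-enters $\Gamma$ at a site $y_i$. We set $y_i=\infty$ if it does not return, and use the convention $X_\infty=\infty$. Let $\cF_\Gamma$ be the $\sigma$-algebra generated by the successive pieces of the path in $\Gamma$, with their holding times, and by the $w_i$. It increases with $\Gamma$. By the Markov property, the excursions are independent given $\cF_\Gamma$. The $i$-th one is the Doob transform, by $k_i(x)=P_x[X_{H_\Gamma}=y_i]$, of the walk started at $w_i$ and killed in $\Gamma$. Its Green function is $g^i(w,x)=g_U(w,x)k_i(x)/k_i(w)$, so that
\begin{equation}
m_\Gamma(x):=E_0[L_x\mid\cF_\Gamma]=\sum_ig^i(w_i,x),\qquad x\in U.
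\end{equation}

\begin{lem}\label{exc}
Let $\ell\ge C$ and $U_\ell=\{x;\ d_\infty(x,\Gamma)\ge\ell\}$. The following holds given $\cF_\Gamma$.

{\rm(i)} For $x\in U_\ell$ one has $g^i(w,x)\le C(g(w,x)+\ell^{2-d})$ whenever $k_i(w)>0$. Moreover $m_\Gamma(x')=m_\Gamma(x)(1+O(|x'-x|/\ell))$ for $x'\in B(x,\ell/4)$.

{\rm(ii)} If $V\ge0$ is finitely supported in $U_\ell$, with $\|GV\|_\infty\le1$ and $|V|\le\ell^{d-2}$, then
\begin{equation}\label{expm}
\log E_0\big[e^{\lambda\la V,L\ra}\mid\cF_\Gamma\big]\le(\lambda+C\lambda^2)\la V,m_\Gamma\ra\quad\text{for }|\lambda|\le c.
\end{equation}

{\rm(iii)} Let $x\in U_\ell$ and $F\subset B(x,r)$, with $1\le r\le c\ell$. The $i$-th excursion visits $F$ with probability $(1+O(r/\ell))\cp(F)\,g^i(w_i,x)$. Given that it does, the law of its part between the first and the last visit to $F$ is at most $(1+Cr/\ell)\,\bar\nu_F$.
\end{lem}

\begin{proof}
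(i) If $w\in B(x,\ell/2)$, then $k_i(x)\le Ck_i(w)$ by the Harnack inequality, and so $g^i(w,x)\le Cg(w,x)$. For other $w$, the Markov property bounds $g^i(w,x)$ by the maximum of $g^i(\cdot,x)$ over $\partial_iB(x,\ell/2)$, which is at most $C\ell^{2-d}$. The last claim holds because $g^i(w_i,\cdot)$ is a product of two non-negative harmonic functions on $B(x,\ell/2)$.

(ii) Let $Y_i$ be the integral of $V$ along the $i$-th excursion. By (i), $\sum_xg^i(w,x)V(x)\le C$ for all $w$. Kac's moment formula gives $E[Y_i^k]\le k!\,C^{k-1}E[Y_i]$, the expectations being conditional on $\cF_\Gamma$. Hence $E[e^{\lambda Y_i}]\le1+(\lambda+C\lambda^2)E[Y_i]$, and we multiply over $i$.

(iii) Let $(x_0,\dots,x_m)$ be a path in $U$ with $x_0,x_m\in F$. The probability that it is the sequence of sites from the first to the last visit to $F$ equals
\[
\frac1{k_i(w_i)}\Big(\frac1{2d}\sum_{w\sim x_0}g_{U\setminus F}(w,w_i)\Big)(2d)^{-m}\Big(\frac1{2d}\sum_{w\sim x_m}P_w[X_{H_\Gamma}=y_i,\ H_F\ge H_\Gamma]\Big).
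\]
We apply Lemma \ref{ratio} to the first bracket with $v=g_U(\cdot,w_i)$, and to the second with $v=k_i$. The product becomes $(1+O(r/\ell))\,g^i(w_i,x)$ times the weight (\ref{nu}). Finally, the paths that leave $U$ have $\bar\nu_F$-measure at most $C(r/\ell)^{d-2}$.
\end{proof}

We turn to the coarse-graining. Let $s$ be a large integer and $u\in(0,u_*)$. For $z\in\Z^d$, let $\mu_z$ be the uniform probability on the lattice points of $sz+[0,s)^d$. We say that $z$ is
\begin{itemize}
\item \emph{good} if $\cV\cap B(sz',s)$ has a component of diameter at least $s/5$ for $z'=z$ and for each $z'\sim z$, and any two components of $\cV\cap B(sz,2s)$ of diameter at least $s/5$ are connected in $\cV\cap B(sz,4s)$;
\item \emph{heavy} if $\la\mu_z,L\ra\ge u$;
\item \emph{bad} if it is neither good nor heavy.
\end{itemize}
Let $W$ be the set of $z$ such that $B(sz,s)\subset K_N$, or $B(sz,s)\cap\cC_N\cap\cV$ contains a connected set of diameter at least $s/5$. It does not depend on $u$, and it is finite on $D_N$. If $z\in W$ is good, then the second alternative holds for $z$, and hence for all its neighbours. Therefore
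\begin{equation}\label{W1}
\text{every site of $\partial_iW$ is heavy or bad.}
\end{equation}
Following a vacant path from $x$ towards $K_N$, one also sees that
\begin{equation}\label{W2}
\text{every $x\in\cC_N$ with $\dd(x)\ge s$ lies in $B(sz,s/2)$ for some $z\in W$.}
\end{equation}

\begin{lem}\label{bad}
Let $S$ be a finite set such that the boxes $B(sz,s^d)$, $z\in S$, are at mutual distance at least $2$ and are disjoint from $\Gamma$. Then, for $s\ge C(u)$,
\begin{equation}
P_0[\text{all }z\in S\text{ are bad}\mid\cF_\Gamma]\le\exp(-|S|s^{c}).
\end{equation}
\end{lem}

\begin{proof}
We may enlarge $\Gamma$ to the complement of the union of these boxes. The events $\{z\text{ is bad}\}$, $z\in S$, are then conditionally independent, and we consider one of them. Let $F=B(sz,4s)$, fix $u<u'<u''<u_*$, and set $m_0=\lceil u'\cp(F)\rceil\le Cs^{d-2}$. We also condition on which excursions visit $F$, and let $m$ be their number. By Lemma \ref{exc}(iii), the parts between the first and last visits to $F$ of the first $m\wedge m_0$ of them have a joint law bounded by
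\[
(1+Cs^{1-d})^{m_0}\,\bar\nu_F^{\otimes(m\wedge m_0)}\le2\,\bar\nu_F^{\otimes(m\wedge m_0)}.
\]
It thus suffices to consider i.i.d.\ paths of law $\bar\nu_F$.

Suppose that $m\le m_0$. We realize the paths as the $m$ interlacement trajectories visiting $F$ with the smallest labels. Except on an event of probability $e^{-c(u)s}$, all these labels are at most $u''$. The vacant set of the paths in $F$ is then $\cV^v\cap F$ for some $v\le u''$. By Theorem \ref{B}, $z$ fails to be good with probability at most $C(u)e^{-s^c}$.

Suppose that $m>m_0$. The contribution of one path to $s^{d-2}\la\mu_z,L\ra$ has mean $s^{d-2}/\cp(F)$, because $Ge_F=1$ on $F$. It has bounded exponential moments by (\ref{kha}), because $\|G\mu_z\|_\infty\le Cs^{2-d}$. Since $u'>u$, the first $m_0$ paths already make $z$ heavy, except on an event of probability $e^{-c(u)s^{d-2}}$.
\end{proof}

\begin{lem}\label{apriori}
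There is a constant $p\ge2$ such that $P_0[D_N,\ \cC_N\not\subset B(0,N^p)]\le e^{-N^{d-1}}$ for large $N$.
\end{lem}

\begin{proof}
Let $r\ge N^2$, and suppose that $\cC_N$ is contained in $B(0,2r)$ but not in $B(0,r)$. Take $s=\lfloor r^{1/(2d)}\rfloor$ and $u=u_*/2$. By (\ref{W2}), a site $z\in W$ of maximal sup-norm satisfies $r/2\le|sz|_\infty\le3r$. By (\ref{W1}) it is heavy or bad. By (\ref{kha}) and Lemma \ref{bad} with $\Gamma=\{0\}$, the probability that there is such a site is at most $e^{-r^c}$. We sum over $r=2^kN^p$, $k\ge0$, and choose $p$ large.
\end{proof}

From now on
\begin{equation}
s=\big\lceil e^{\sqrt{\log N}}\,\big\rceil,\qquad\theta=s^{2-d}\log^2N.
\end{equation}
Every fixed positive power of $s$ is $N^{o(1)}$ and eventually exceeds every power of $\log N$. Among any $s^{d^2}t$ sites, one can find at least $t$ that are separated as in Lemma \ref{bad}. A union bound therefore gives, for large $N$, for $t\ge1$, and for any $\Lambda\subset B(0,4N^p)$ at distance more than $s^d$ from $\Gamma$,
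\begin{equation}\label{badcount}
P_0\big[\,\#\{z\text{ bad};\ sz\in\Lambda\}\ge s^{d^2}t\ \big|\ \cF_\Gamma\big]\le N^{-t}.
\end{equation}
On $D_N$, we measure the part of $\cC_N$ beyond distance $a$ from $NK$ by
\begin{equation}
W^a=\{z\in W;\ \dd(sz)\ge a\},\qquad\Pi(a)=s^{d-1}\per(W^a).
\end{equation}
By (\ref{W2}) and Lemma \ref{perim}(i), for $a\ge0$,
\begin{equation}\label{cover}
\begin{gathered}
\{x\in\cC_N;\ \dd(x)\ge a+s\}\text{ is covered by boxes with integer radii }R_i\ge s\\
\text{such that }\textstyle\sum_iR_i^{d-1}\le C\,\Pi(a).
\end{gathered}
\end{equation}

\section{The occupation profile}

In this section we prove Theorem \ref{T3}(i), in a form that is uniform in the test function. We also obtain a first bound on $\Pi(\delta N)$, which will start the iteration of Section 4. Both come from the next proposition, which says that every nearly optimal way of disconnecting has the profile $u_*h_N^2$.

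\begin{prop}\label{profile}
For $\eps,\delta>0$ there is $\gamma>0$ with the following property. For large $N$, every event $A\subset D_N$ with $P_0[A]\ge e^{-(u_*+\gamma)\kappa_N}$ contains an event $A'$ of positive probability such that
\begin{equation}
\cE(\varphi_{A'}-\sqrt{u_*}\,h_N)\le\eps N^{d-2},\qquad\text{and}\qquad\Pi(\delta N)\le\eps N^{d-1}\ \text{ on }A'.
\end{equation}
\end{prop}

\begin{proof}
Let $\gamma$ be small. The constants in this proof do not depend on $\gamma$, although the meaning of ``large $N$'' does. We set $n=N/s$ and $\kappa=s^{2-d}\kappa_N$, and define heavy sites with $u=u_*-\gamma$. Let $\Phi$ be the set of heavy $z$ with $sz\in B(0,2N^p)$. We use Lemma \ref{apriori}, and (\ref{badcount}) with $\Gamma=\{0\}$ and $t=N^{d-2}$. After removing a negligible part of $A$, we may assume that on $A$ one has $\cC_N\subset B(0,N^p)$ and, by (\ref{W1}),
\begin{equation}\label{b}
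|\partial_iW\setminus\Phi|\le b:=2s^{d^2}N^{d-2}=o(n^{d-1}).
\end{equation}

\emph{Step 1: an upper bound on $\cp(\Phi)$.} Let $\Phi'=\Phi$ if $\cp(\Phi)\le2\kappa$. Otherwise let $\Phi'$ be a subset of $\Phi$ with capacity in $[2\kappa,2\kappa+1]$. Lemma \ref{sparse} provides $S\subset\Phi'$ with $\cp(S)=(1-o(1))\cp(\Phi')$ and $|S|\le CN^{d-2}/\log^2N$. There are only $e^{o(N^{d-2})}$ possible values of $S$. Hence $S$ is constant on an event $A'\subset A$ with $P_0[A']\ge e^{-(u_*+2\gamma)\kappa_N}$.

Let $\varphi=\varphi_{A'}$ and $\bar\varphi(z)=\la\mu_z,\varphi^2\ra^{1/2}$. For a unit vector $e$, the triangle inequality in $L^2(\mu_z)$ and the Cauchy--Schwarz inequality give
\[
\sum_z(\bar\varphi(z+e)-\bar\varphi(z))^2\le s^{-d}\sum_x(\varphi(x+se)-\varphi(x))^2\le s^{2-d}\sum_x(\varphi(x+e)-\varphi(x))^2.
\]
Together with Lemma \ref{DV}, this yields
\begin{equation}\label{en}
s^{d-2}\cE(\bar\varphi)\le\cE(\varphi)\le(u_*+3\gamma)\kappa_N.
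\end{equation}
The sites of $S$ are heavy on $A'$, so $\bar\varphi\ge\sqrt{u'}$ on $S$, where $u'=u_*-2\gamma$. By (\ref{hardy}),
\begin{equation}\label{phiS}
0\le\cE(\bar\varphi-\sqrt{u'}\,h_S)\le(u_*+3\gamma)\kappa-u'\cp(S).
\end{equation}
Thus $\cp(S)\le(1+C\gamma)\kappa$. For small $\gamma$ this forces $\Phi'=\Phi$ on $A'$, and therefore
\begin{equation}\label{capPhi}
\cp(\Phi)\le(1+C\gamma)\kappa,\qquad\cE(h_\Phi-h_S)=o(\kappa)\qquad\text{on }A'.
\end{equation}

\emph{Step 2: identification of $h_\Phi$.} By (\ref{ass}), we can mollify the equilibrium measure of a large compact subset of $\mathring K$ and obtain a smooth $\rho\ge0$, compactly supported in $\mathring K$, such that
\[
\Psi:=c_d|\cdot|^{2-d}*\rho\le h,\qquad(1-\gamma/2)\Cp(K)\le\textstyle\int\rho\le\Cp(K).
\]
Let $\rho_n(z)=\rho(z/n)/(dn^2)$ and $\Psi_n=G\rho_n$. By Riemann sum approximation, $\Psi_n-\Psi(\cdot/n)\to0$ uniformly, $n|\nabla\Psi_n|$ stays bounded, and for large $N$
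\begin{equation}\label{rho}
|\rho_n|\ge(1-\gamma)\kappa,\qquad\cE(\Psi_n)\le(1+\gamma)\kappa.
\end{equation}
Fix a path in $A'$ and let $\psi=\max(h_\Phi,1_W)$. Let $\xi$ be equal to $\nabla\psi$, except on the edges joining $\partial_iW\setminus\Phi$ to the complement of $W$, where we set $\xi=0$. Then $\|\nabla\psi-\xi\|_1\le2db$, and on each edge $\xi$ equals either $\nabla h_\Phi$ or $0$. Since $\psi=1$ on the support of $\rho_n$, (\ref{hardy}) and (\ref{b}) give
\[
|\rho_n|=(\nabla\Psi_n,\nabla\psi)=(\nabla\Psi_n,\xi)+o(\kappa).
\]
So $(\nabla\Psi_n,\xi)\ge(1-2\gamma)\kappa$. On the other hand, $\|\nabla\Psi_n\|^2$ and $\|\xi\|^2\le\cp(\Phi)$ are both at most $(1+C\gamma)\kappa$. It follows that both are at least $(1-C\gamma)\kappa$, and that
\begin{equation}\label{xi}
\|\xi-\nabla\Psi_n\|^2\le C\gamma\kappa,\qquad\|\nabla h_\Phi-\xi\|^2=\cp(\Phi)-\|\xi\|^2\le C\gamma\kappa.
\end{equation}

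\emph{Step 3: identification of $\varphi$.} We now know that $\cp(S)\ge(1-C\gamma)\kappa$. Hence (\ref{phiS}), (\ref{capPhi}) and (\ref{xi}) give $\cE(\bar\varphi-\sqrt{u_*}\,\Psi_n)\le C\gamma\kappa$, and so
\[
\la\rho_n,\bar\varphi\ra=\cE(\Psi_n,\bar\varphi)\ge(\sqrt{u_*}-C\sqrt\gamma)\kappa.
\]
We return to the original lattice with $\hat\rho=s^{d-2}\sum_z\rho_n(z)\mu_z$. This measure is supported in $K_N$ and satisfies, as in (\ref{rho}), $|\hat\rho|\ge(1-\gamma)\kappa_N$ and $\cE(G\hat\rho)\le(1+\gamma)\kappa_N$. The Poincar\'e inequality in cubes of side $s$ gives
\[
\sum_z\big(\bar\varphi(z)-\la\mu_z,\varphi\ra\big)^2\le Cs^{2-d}\cE(\varphi)\le Cn^{d-2}.
\]
Since $\sum_z\rho_n(z)^2=O(n^{d-4})$, we obtain $\la\hat\rho,\varphi\ra\ge(\sqrt{u_*}-C\sqrt\gamma)\kappa_N$. Expanding the squares, and using (\ref{hardy}), (\ref{conv}) and (\ref{en}), we find
\[
\cE(\varphi-\sqrt{u_*}\,G\hat\rho)\le C\sqrt\gamma\,\kappa_N,\qquad\cE(h_N-G\hat\rho)\le C\gamma\kappa_N.
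\]
For small $\gamma$ this proves the first claim.

\emph{Step 4: the perimeter.} Let $3a=1-\sup\{h(z);\ d_\infty(z,K)\ge\delta\}$ and $f=(\psi-\Psi_n-a)_+$. For large $N$ we have $f\ge a$ on $W^{\delta N}$. The support of $f$ is contained in $W\cup\{h_\Phi\ge a\}$. This set has at most $C(\delta)n^d$ points, by (\ref{vol}), (\ref{b}), (\ref{capPhi}) and Lemma \ref{perim} with $\chi=1$. By (\ref{coarea}), the Cauchy--Schwarz inequality and (\ref{xi}),
\[
a\per(W^{\delta N})\le\|\nabla f\|_1\le C(\delta)n^{d/2}\|\xi-\nabla\Psi_n\|+2db\le C(\delta)\sqrt\gamma\,n^{d-1}.
\]
For small $\gamma$ this proves the second claim.
\end{proof}

\begin{cor}\label{conc}
For $\eps,\delta>0$ there is $c=c(\eps,\delta)>0$ such that, for large $N$,
\begin{equation}\label{conc1}
Q_N[\Pi(\delta N)>\eps N^{d-1}]\le e^{-cN^{d-2}},
\end{equation}
and, for every finitely supported $V\ge0$ with $\|GV\|_\infty\le1$ and $|V|\le N^{d-2}$,
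\begin{equation}\label{conc2}
Q_N\big[\,|\la V,L-u_*h_N^2\ra|>\eps N^{d-2}\big]\le e^{-cN^{d-2}}.
\end{equation}
\end{cor}

\begin{proof}
By Proposition \ref{profile}, the event $D_N\cap\{\Pi(\delta N)>\eps N^{d-1}\}$ has $P_0$-probability less than $e^{-(u_*+\gamma)\kappa_N}$. Dividing by the lower bound of Theorem \ref{A} gives (\ref{conc1}). Next, if $\cE(\varphi_{A'}-\sqrt{u_*}h_N)\le\eps'N^{d-2}$, then (\ref{hardy}) and the triangle inequality in $L^2(V)$ give
\[
\Big|E_0[\la V,L\ra\mid A']^{1/2}-\la V,u_*h_N^2\ra^{1/2}\Big|\le(\sqrt{\eps'}+1/N)N^{(d-2)/2}.
\]
For $\eps'$ small in terms of $\eps$, such an $A'$ cannot be contained in either of the two events $\{\pm\la V,L-u_*h_N^2\ra>\eps N^{d-2}\}$. We conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(i)]
We may assume that $f\ge0$. We apply (\ref{conc2}) to a small multiple of $N^{-2}f(\cdot/N)$. By (\ref{conv}) and dominated convergence, $N^{-d}\sum_xf(x/N)h_N(x)^2\to\int fh^2\,dz$.
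\end{proof}

\section{Confinement of the vacant cluster}

This section is devoted to the proof of Theorem \ref{T1}. We fix $\delta\in(0,1)$. The constants $C_0,\dots,C_4$ do not depend on $\delta$. The other constants may do so, and none of them depends on the parameters $\eps,\eta,j$ introduced below.

The first lemma compares the probability of almost disconnecting $K_N$ with that of disconnecting it. Let $K_N\subset\Gamma\subset\{\dd\le N\}$ and $t\le N^{d-2}$. We define $E(\Gamma,t)$ as the event that there are boxes $B(x_i,R_i)$ meeting $\Gamma$, with integer radii $R_i\ge s$ and $\sum_iR_i^{d-2}\le t$, such that every path in $\cV\cap\Gamma$ from $K_N$ to $\partial_i\Gamma$ meets one of them. This event belongs to $\cF_\Gamma$.

\begin{lem}\label{seal}
For large $N$, one has $P_0[E(\Gamma,t)]\le e^{C_1t}P_0[D_N]$.
\end{lem}

\begin{proof}
Let $\sigma$ be the first time at which such boxes exist for the complement of $X_{[0,\sigma]}$ in place of $\cV$. This is a stopping time. It is finite exactly on $E(\Gamma,t)$, and then $X_\sigma\in\Gamma$. At time $\sigma$ we choose a suitable family of boxes. We then ask the walk, for each $i$ in turn, to visit $x_i$ and afterwards to disconnect $B(x_i,R_i)$ from $\partial_iB(x_i,2R_i)$. At the moment when such a task is completed, the walk is in $B(x_i,2R_i)\subset B(0,CN)$. By the strong Markov property and (\ref{box}), the $i$-th task succeeds with conditional probability at least $cN^{2-d}e^{-CR_i^{d-2}}$. As $R_i\ge s$, this is at least $e^{-C_1R_i^{d-2}}$. If all tasks succeed, no vacant path can lead from $K_N$ to infinity.
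\end{proof}

We now set up the iteration. Let $\beta=\sup\{h(z);\ d_\infty(z,K)\ge\delta/4\}<1$, and define three levels $u_1<u_\infty<u<u_*$ by
\[
u_1=\beta u_*,\qquad u_\infty=\frac{2\beta+1}3u_*,\qquad u=\frac{\beta+2}3u_*.
\]
Heavy and bad sites refer to this $u$. For small $\eps,\eta>0$ and $j\ge1$, let
\begin{equation}
\ell_j=\frac{\delta N}{20j^2},\qquad\eps_j=\frac\eps{j^2},\qquad r_j=\eps_j\ell_j,\qquad t_j=\eta\,2^{-j}N^{d-2},
\end{equation}
and
\begin{equation}
a_1=\frac{\delta N}2,\qquad a_{j+1}=a_j+5\ell_j,\qquad u_{j+1}=u_j+C_0\eps_j.
\end{equation}
Note that $a_j\le0.92\,\delta N$ for all $j$. The constant $C_0$ is chosen in Step 2 below. We then fix $\eps$ so small that $u_j\le u_\infty$ for all $j$, and $\eta$ is chosen last. Let $J$ be the largest $j$ with $t_j\ge2N^{1/4}$. Then $J\le C\log N$, so that $\ell_j\ge cN/\log^2N$ for $j\le J+1$.

We write $\Sigma(a)=\{x;\ a\le\dd(x)\le3N^p-a\}$, and $\bar L(x,r)$ for the average of $L$ over $B(x,r)$. Let $\cH_j$ be the event that
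\begin{equation}
\cC_N\subset B(0,N^p),\qquad\Pi(a_j)\le t_j\ell_j,\qquad\bar L(x,r_j)\le u_j\ \text{ for all }x\in\Sigma(a_j).
\end{equation}
We denote by $V_{x,r}$ the measure of mass $cr^{d-2}$ that is uniform on $B(x,r)$, where $c\le1$ is a constant for which $\|GV_{x,r}\|_\infty\le1$. Since $\beta^2<\beta$, it follows from Lemma \ref{apriori}, Theorem \ref{A}, (\ref{conv}) and Corollary \ref{conc}, applied to the measures $V_{x,r_1}$, that
\begin{equation}\label{H1}
Q_N[\cH_1]\ge1-e^{-c(\eps,\eta)N^{d-2}}\quad\text{for large }N.
\end{equation}

\begin{prop}\label{step}
One can choose $C_0,\eps,\eta$ so that the following holds for large $N$ and all $j\le J$. On $\cH_j$, apart from an event of $Q_N$-probability at most $4e^{-t_j}$, the event $\cH_{j+1}$ occurs and
\begin{equation}\label{rec}
\Pi(a_{j+1})\le C\Big(t_j^{\frac{d-1}{d-2}}+s^{d^2+d}\,t_j+t_j^{\frac d{d-1}}\ell_j^{\frac1{d-1}}\Big).
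\end{equation}
\end{prop}

\begin{proof}
Let $\Gamma=\{\dd\le a_j+\ell_j\}$.

\emph{Step 1: comparison with the free walk outside $\Gamma$.} We call the sets $\{k\le\dd<k+1\}$, $k\in\Z$, \emph{layers}. A box of radius $R\ge1$ meets at most $4R$ layers. There are at least $\ell_j/2$ layers with $a_j+s\le k\le a_j+\ell_j-2$, and a path from $K_N$ to $\partial_i\Gamma$ meets each of them. On $\cH_j$, consider the boxes given by (\ref{cover}) with $a=a_j$. By averaging, for one of these layers the boxes that meet it satisfy
\[
\sum_iR_i^{d-2}\le C\,\Pi(a_j)/\ell_j\le C_2t_j.
\]
Hence $\cH_j\subset E(\Gamma,C_2t_j)$. As the latter event is in $\cF_\Gamma$, Lemma \ref{seal} shows that for every event $A$, with $C_3=C_1C_2$,
\begin{equation}\label{transfer}
Q_N[A\cap\cH_j]\le\frac{P_0[A\cap E(\Gamma,C_2t_j)]}{P_0[D_N]}\le e^{C_3t_j}\,\big\|P_0[A\mid\cF_\Gamma]\big\|_\infty.
\end{equation}
In Steps 2 to 4 we discard four events, each of conditional probability at most $e^{-(C_3+1)t_j}$.

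\emph{Step 2: the density stays below $u_\infty$.} Let $x\in\Sigma(a_j+2\ell_j)$ and $V=V_{x,r_j}$. By Lemma \ref{exc}(i), $\la V,m_\Gamma\ra\ge(1-C\eps_j)|V|\,m_\Gamma(x)$. We apply (\ref{expm}) with $\ell=\ell_j/2$ and $\lambda=-\eps_j$. On the event $\{m_\Gamma(x)>u_j+C_4\eps_j\}$ it gives
\[
P_0[\bar L(x,r_j)\le u_j\mid\cF_\Gamma]\le\exp\Big\{\eps_j|V|\big(u_j-(1-C\eps_j)(u_j+C_4\eps_j)\big)\Big\}\le e^{-\eps_j^2|V|},
\]
provided that $C_4$ is large and $\eps$ is small. Consider the $\cF_\Gamma$-measurable event
\[
\mathcal M=\{m_\Gamma\le u_j+C_4\eps_j\text{ on }\Sigma(a_j+2\ell_j)\}.
\]
For $x\in\Sigma(a_{j+1})$ and $V'=V_{x,r_{j+1}}$, (\ref{expm}) with $\lambda=\eps_j$ gives, on $\mathcal M$,
\[
P_0[\bar L(x,r_{j+1})>u_{j+1}\mid\cF_\Gamma]\le\exp\Big\{\eps_j|V'|\big((1+C\eps_j)(u_j+C_4\eps_j)-u_{j+1}\big)\Big\}\le e^{-\eps_j^2|V'|},
\]
provided that $C_0\ge C_4$ is large. Both $\eps_j^2|V|$ and $\eps_j^2|V'|$ are at least $c\eps^dj^{-4d}N^{d-2}$. If $\eta$ is small, this exceeds $(C_3+2)t_j$ for all $j$. There are fewer than $e^{t_j}$ choices of $x$. So, by (\ref{transfer}), on $\cH_j$ and outside an event of $Q_N$-probability $2e^{-t_j}$, the event $\mathcal M$ occurs and $\bar L(\cdot,r_{j+1})\le u_{j+1}$ on $\Sigma(a_{j+1})$.

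\emph{Step 3: the heavy sites.} Let $\Phi$ be the set of heavy $z$ with $sz\in\Sigma(a_j+3\ell_j)$, and suppose that $s^{d-2}\cp(\Phi)>C_5t_j$. Passing to a subset of $\Phi$ and applying Lemma \ref{sparse}, we find $S\subset\Phi$ with
\begin{equation}\label{S}
C_5t_j/2\le s^{d-2}\cp(S)\le2C_5t_j,\qquad|S|\le2C_5t_j/\log^2N.
\end{equation}
For large $N$, at most $e^{t_j}$ sets $S\subset\{z;\ sz\in\Sigma(a_j+3\ell_j)\}$ satisfy (\ref{S}). Given such a set, let $V=cs^{d-2}\sum_ze_S(z)\mu_z$. If $x$ is in the support of $\mu_{z'}$, then $s^{d-2}G\mu_z(x)\le Cg(z,z')$. Since $Ge_S\le1$, we have $\|GV\|_\infty\le1$ for a suitable $c$. Moreover $V$ is supported in $\Sigma(a_j+2\ell_j)$, and $|V|\le\ell_j^{d-2}$ if $\eta$ is small. When all sites of $S$ are heavy, $\la V,L\ra\ge u|V|$. On $\mathcal M$, however, $\la V,m_\Gamma\ra\le u_\infty|V|$. By (\ref{expm}) with a small fixed $\lambda>0$, on $\mathcal M$,
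\[
P_0[S\subset\Phi\mid\cF_\Gamma]\le e^{-c|V|}\le e^{-(C_3+2)t_j},
\]
provided that $C_5$ is large. So, by (\ref{transfer}), at the price of a further $e^{-t_j}$ we may assume that
\begin{equation}\label{heavy}
\cp(\Phi)\le C_5t_js^{2-d}.
\end{equation}

\emph{Step 4: the bad sites.} By (\ref{badcount}) and (\ref{transfer}), at the price of a further $e^{-t_j}$ we may assume that there are at most $s^{d^2}t_j$ bad sites $z$ with $sz\in\Sigma(a_j+3\ell_j)$.

\emph{Step 5: the new perimeter.} We apply Lemma \ref{perim}(ii) to $W$, $\Phi$ and
\[
\chi(z)=\min\big\{1,\ (\dd(sz)-a_j-4\ell_j)_+/\ell_j\big\}.
\]
Here $W\cap\{\chi=1\}=W^{a_{j+1}}$. Since $\cC_N\subset B(0,N^p)$, every $z\in\partial_iW$ with $\chi(z)>0$ has $sz\in\Sigma(a_j+3\ell_j)$. By (\ref{W1}) and Step 4, $b\le s^{d^2}t_j$. By Lemma \ref{perim}(i), the sum involving $\chi$ is at most
\[
C\frac s{\ell_j}|W^{a_j}|\le C\frac{s^{1-d}}{\ell_j}(t_j\ell_j)^{\frac d{d-1}}.
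\]
Together with (\ref{heavy}), this proves (\ref{rec}). Finally, let $q_j=t_j/\ell_j^{d-2}$, and note that $q_j\le C\eta$ for all $j$. The right-hand side of (\ref{rec}) equals
\[
Ct_j\ell_j\Big(q_j^{\frac1{d-2}}+s^{d^2+d}/\ell_j+q_j^{\frac1{d-1}}\Big).
\]
For small $\eta$ and large $N$, this is at most $t_j\ell_j/8\le t_{j+1}\ell_{j+1}$. Hence $\cH_{j+1}$ occurs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By (\ref{H1}) and Proposition \ref{step}, the bound (\ref{rec}) holds for $j=J$ outside an event of $Q_N$-probability at most
\[
e^{-c(\eps,\eta)N^{d-2}}+4Je^{-2N^{1/4}}\le e^{-N^{1/4}}.
\]
Since $t_J<4N^{1/4}$ and $d\ge3$, it gives $\Pi(a_{J+1})\le CN^{7/8}$. The boxes of (\ref{cover}) with $a=a_{J+1}$ then meet at most $CN^{7/8}$ layers in total. There are at least $cN$ layers between the distances $a_{J+1}+s$ and $\delta N$, so one of them is disjoint from $\cC_N$. Every point of $\cC_N$ is joined to $K_N$ within $\cC_N$. Therefore $\cC_N\subset\{\dd\le\delta N\}$.
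\end{proof}

\section{Random interlacements and the tilted walk}

In this section we prove Theorems \ref{T3}(ii) and \ref{T2}. We start with the spatial Markov property that follows from Theorem \ref{T1}.

For $\delta>0$, let $D_N^\delta=\{\cC_N\subset\{\dd\le\delta N\}\}\subset D_N$ and $Q_N^\delta=P_0[\,\cdot\mid D_N^\delta]$. By Theorem \ref{T1}, the total variation distance between $Q_N^\delta$ and $Q_N$ tends to zero. A path leaving $K_N$ can be shortened so that only its first site is in $K_N$. Hence $D_N^\delta\in\cF_\Gamma$ as soon as
\begin{equation}\label{Gamma}
\Gamma\supset\{0\}\cup\partial_iK_N\cup\{1<\dd\le\delta N+1\}.
\end{equation}
For such $\Gamma$, \emph{the conditional law of the excursions given $\cF_\Gamma$ is the same under $Q_N^\delta$ as under $P_0$.} What remains is to identify their intensity.

\begin{lem}\label{mean}
Let $x_N/N\to z\notin\partial K$. Let $\Gamma=\Gamma_N$ be finite sets satisfying (\ref{Gamma}) and $\liminf d_\infty(x_N,\Gamma)/N>0$. Then $m_\Gamma(x_N)\to u_*h(z)^2$ in $Q_N^\delta$-probability.
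\end{lem}

\begin{proof}
Let $\eps>0$ be small, and let $\bar m$ be the average of $m_\Gamma$ over $B(x_N,\eps N)$. Given $\cF_\Gamma$, the variable $\bar L(x_N,\eps N)$ has mean $\bar m$. By (\ref{expm}), its conditional variance is at most $C(\eps N)^{2-d}\bar m$. By (\ref{conc2}) and (\ref{conv}), it converges in probability to the average of $u_*h^2$ over $z+[-\eps,\eps]^d$. Chebyshev's inequality shows that $\bar m$ has the same limit. By Lemma \ref{exc}(i), $\bar m=(1+O(\eps))m_\Gamma(x_N)$. We let $\eps\to0$, using that $h$ is continuous at $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
For small $\delta$, the set $\Gamma=\{\dd\le\delta N+1\}\setminus B(x_N,\delta N)$ satisfies (\ref{Gamma}). We work under $Q_N^\delta$ and condition on $\cF_\Gamma$. The excursions visit $x_N+F$ independently. By Lemma \ref{exc}, each does so with probability $O(N^{2-d})$, and the sum of these probabilities is $(1+O(1/N))\cp(F)\,m_\Gamma(x_N)$. By Lemma \ref{mean}, the number of excursions that visit $x_N+F$ converges in law to a Poisson variable with mean $u_*h(z)^2\cp(F)$. By Lemma \ref{exc}(iii), their parts between the first and last visits are independent, and each has a law within $O(1/N)$ of $\bar\nu_{x_N+F}$ in total variation. In the limit we obtain the description of interlacements given below (\ref{nu}).
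\end{proof}

We turn to the tilted walk. Since $-\Delta h_N=e_{K_N}$ and $h_N=1$ on $K_N$, the tilted walk run up to a stopping time $\sigma$ has, on $\{\sigma<\infty\}$, the density
\begin{equation}\label{dens}
\frac{h_N(X_\sigma)}{h_N(X_0)}\exp\int_0^\sigma e_{K_N}(X_t)\,dt
\end{equation}
with respect to the simple random walk. Taking $\sigma=H_{K_N}$ shows that it enters $K_N$ almost surely from any starting point. It is therefore recurrent.

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Step 1: regeneration.} Fix $a>0$ with $[-3a,3a]^d\subset K$, and let $B_1=B(0,aN)$ and $B_2=B(0,2aN)$. A \emph{crossing} is a piece of the path from an entrance in $B_1$ to the next exit from $B_2$. The first crossing starts at time $0$, and each later one starts at the first return to $B_1$ after the previous one. Inside $B_2$ the tilted walk moves like the simple random walk.

Let $\mathsf p(y,y')=P_y[X_{T_{B_2}}=y']$. By the Harnack inequality, there is a constant $\vartheta>0$ such that $\vartheta\,\mathsf p(0,\cdot)\le\mathsf p(y,\cdot)\le\vartheta^{-1}\mathsf p(0,\cdot)$ for $y\in B_1$. We mark the first crossing. We mark each later crossing, going from $y$ to $y'$, independently with probability $\vartheta\,\mathsf p(0,y')/\mathsf p(y,y')\ge\vartheta^2$. Given the past up to its start, a later crossing is then marked with probability $\vartheta$, and in that case its endpoint has law $\mathsf p(0,\cdot)$.

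Removing the marked crossings cuts the path into \emph{blocks}. Under $P_0$ these are i.i.d., up to the first infinite one. We denote the finite blocks by $\omega_1,\dots,\omega_{\cN}$ and the infinite one by $\omega_\infty$. Let $\pi_f$ and $\pi_\infty$ be the restrictions of the law of a block to finite and to infinite paths. Let $I(\omega)$ be the integral of $e_{K_N}$ along $\omega$. By (\ref{dens}) and recurrence, the blocks under $\widetilde P_N$ are i.i.d.\ with law $\widetilde\pi=e^{I}\pi_f$.

The event $D_N$ does not depend on the trace in $B_2$. So both $D_N$ and $\la e_{K_N},L\ra$ are functions of the blocks, symmetric in $\omega_1,\dots,\omega_{\cN}$. Given the blocks, the marked crossings are independent bridges, with the same law under $Q_N$ and $\widetilde P_N$. Under $\widetilde P_N$, each crossing lasts at least $cN^2$ with conditional probability at least $c$. The $k$-th block therefore ends after time $TN^2$ with a probability that tends to one as $k\to\infty$, uniformly in $N$. It suffices to prove that, for each fixed $k$,
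\begin{equation}\label{goal}
\text{the law of $(\omega_1,\dots,\omega_k)$ under $Q_N$ is at total variation distance $o(1)$ from $\widetilde\pi^{\otimes k}$.}
\end{equation}

\emph{Step 2: the number of blocks.} Under $P_0$ a block is infinite with probability at least $c$. By Theorem \ref{A}, it follows that $Q_N[\cN>N^d]\to0$. For a lower bound, we condition on the path outside all crossings and on the endpoints of the crossings. This determines $D_N$ and the number $\cN'$ of crossings. By the Harnack inequality, each crossing spends a conditional mean time at most $CN^2$ in $B_1$. By Theorem \ref{T3}(i), the total time spent in $B_1$ exceeds $cN^d$ with $Q_N$-probability tending to one. Markov's inequality gives $\limsup_NQ_N[\cN'<\zeta N^{d-2}]\le C\zeta$ for $\zeta>0$. The marks are conditionally independent, each with probability at least $\vartheta^2$. Hence
\begin{equation}\label{many}
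\limsup_NQ_N[\cN<\zeta N^{d-2}]\le C\zeta.
\end{equation}

\emph{Step 3: entropy.} Let $\eps>0$ be small and $A=\{\la e_{K_N},L\ra\ge(u_*-\eps)\kappa_N\}$. By (\ref{conc2}), applied to a multiple of $e_{K_N}$, we have $Q_N[A]\to1$. On $\{\cN=j\}$, the blocks have under $Q_N$ the distribution
\[
\frac{1_{D_N}}{P_0[D_N]}\exp\Big\{-\sum_{i\le j}I(\omega_i)-(1-\eps)I(\omega_\infty)\Big\}\ \widetilde\pi^{\otimes j}\otimes\big(e^{(1-\eps)I}\pi_\infty\big).
\]
On $A$, the exponential is at most $e^{-(1-\eps)(u_*-\eps)\kappa_N}$. By (\ref{kha}), the measure $e^{(1-\eps)I}\pi_\infty$ has mass at most $1/\eps$. Consider a value $j\in[\zeta N^{d-2},N^d]$ with $Q_N[\cN=j,A]\ge N^{-d-1}$. By Theorem \ref{A}, the law of $(\omega_1,\dots,\omega_j)$ under $Q_N[\,\cdot\mid\cN=j,A]$ is at most $e^{C\eps N^{d-2}}\widetilde\pi^{\otimes j}$ for large $N$. Its relative entropy with respect to $\widetilde\pi^{\otimes j}$ is thus at most $C\eps N^{d-2}$.

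This law is exchangeable, and relative entropy with respect to a product measure is superadditive. The first $k$ blocks therefore have relative entropy at most
\[
C\eps N^{d-2}/\lfloor j/k\rfloor\le Ck\eps/\zeta
\]
with respect to $\widetilde\pi^{\otimes k}$. By Step 2, the other values of $j$ have total probability at most $C\zeta+o(1)$. By Pinsker's inequality, the distance in (\ref{goal}) is at most $C\sqrt{k\eps/\zeta}+C\zeta+o(1)$. We let $\eps\to0$ and then $\zeta\to0$.
\end{proof}

\section{Long excursions and the disconnection time}

In this last section we prove Theorems \ref{T5} and \ref{T4}. We fix an integer $R$ with $K\subset[2-R,R-2]^d$, and take $\Gamma=B(0,RN)$ and $U=\Z^d\setminus\Gamma$. This set satisfies (\ref{Gamma}) with $\delta=1$, and we work under $Q_N^1$. We write $O_P(b_N)$ for a random variable whose ratio to $b_N$ is tight. The index $i$ runs over the finite excursions only.

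We first replace $\tau_N$ by the time $\sigma_N$ at which the walk leaves $\Gamma$ for good. On $D_N^1$ one has $\tau_N\le\sigma_N$. Since $D_N=\{\tau_N<\infty\}$, the path after $\tau_N$ is a simple random walk under $Q_N$. From any starting point, such a walk visits $B(0,MN)$ after time $tN^2$ with probability at most $C(M)t^{1-d/2}$. Consequently, for fixed $M$,
\begin{equation}\label{after}
\begin{gathered}
\sigma_N-\tau_N=O_P(N^2),\qquad\operatorname{diam}X_{[\tau_N,\sigma_N]}=O_P(N),\\
\text{and the time spent in $B(0,MN)$ after $\tau_N$ is $O_P(N^2)$.}
\end{gathered}
\end{equation}

Far from $\Gamma$, an excursion feels its endpoints only through the number
\begin{equation}
\theta_i=\frac{(1-h_\Gamma(w_i))\,e_\Gamma(y_i)}{k_i(w_i)}.\qquad\text{We set }\ \Theta=\sum_i\theta_i.
\end{equation}
Indeed, let $M_0$ be a large constant and $|x|\ge M_0N$. Lemma \ref{ratio}, applied to $F=\Gamma$ and $v=g(\cdot,x)$ with no killing, gives
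\begin{equation}\label{far}
\begin{gathered}
g_U(w_i,x)=(1-h_\Gamma(w_i))\,g(x)\,(1+O(N/|x|)),\qquad k_i(x)=e_\Gamma(y_i)\,g(x)\,(1+O(N/|x|)),\\
g^i(w_i,x)=\theta_i\,g(x)^2\,(1+O(N/|x|)).
\end{gathered}
\end{equation}

\begin{lem}\label{Theta}
One has $\max_i\theta_i\le CN^{d-2}$. Moreover, in $Q_N^1$-probability,
\begin{equation}
N^{-2(d-2)}\,\Theta\longrightarrow\Theta_*:=u_*\Cp(K)^2/d^2.
\end{equation}
\end{lem}

\begin{proof}
The first claim follows from (\ref{far}) and Lemma \ref{exc}(i), at a point $x$ with $|x|$ close to $M_0N$. Now let $|z|>M_0$ and $x_N/N\to z$. The infinite excursion contributes $O(N^{2-d})$ to $m_\Gamma(x_N)$. By (\ref{far}) and Lemma \ref{mean},
\[
\Theta\,g(x_N)^2\,(1+O(1/|z|))=u_*h(z)^2+o(1)\quad\text{in probability}.
\]
We let $|z|\to\infty$, using $h(z)\sim c_d\Cp(K)|z|^{2-d}$ and $g(x)\sim dc_d|x|^{2-d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
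By (\ref{after}) it suffices to consider $X_{[0,\sigma_N]}$. Let $A\subset\R^d\setminus\{0\}$ be a finite union of closed cubes, or a set $\{|z|\ge r\}$. Let $A_N=N^2A\cap\Z^d$ and $v(w)=E_w[g(X_{H_{A_N}}),\,H_{A_N}<\infty]$. We use (\ref{far}) for $k_i$, and then Lemma \ref{ratio} for $v$, with $F=\Gamma$ and killing in $A_N$. Given $\cF_\Gamma$, the $i$-th excursion visits $A_N$ with probability
\[
\frac{E_{w_i}[k_i(X_{H_{A_N}}),\,H_{A_N}<H_\Gamma]}{k_i(w_i)}=(1+O(1/N))\,\theta_i\,v(0).
\]
By the invariance principle, $N^{2(d-2)}v(0)\to dc_d\,\mathsf v(0)$. Here $\mathsf v(z)$ is the mean of $|\cdot|^{2-d}$ at the entrance point in $A$ of a Brownian motion started at $z$, the value being $0$ if $A$ is never entered. The excursions are conditionally independent, so Lemma \ref{Theta} yields
\begin{equation}\label{avoid}
Q_N^1[X_{[0,\sigma_N]}\cap A_N=\emptyset]\longrightarrow\exp\{-dc_d\,\Theta_*\,\mathsf v(0)\}.
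\end{equation}
For $A=\{|z|\ge r\}$ we have $\mathsf v(0)=r^{2-d}$. This gives the last claim of the theorem, as well as tightness for the Hausdorff distance.

Let $A$ be a finite union of cubes. We use the classical behaviour of harmonic functions under inversion; see Section 3.2 of \cite{JL} for its counterpart for Brownian excursions from a point. The Kelvin transform $|z|^{2-d}\mathsf v(\iota z)$ is continuous away from $0$, equals $1$ on $\iota A$, and is harmonic off $\iota A\cup\{0\}$. It is bounded near $0$, so that this singularity is removable, and it is asymptotic to $\mathsf v(0)|z|^{2-d}$ at infinity. It is therefore the equilibrium potential of $\iota A$, and $\mathsf v(0)=c_d\Cp(\iota A)$. The limit in (\ref{avoid}) is thus $e^{-\alpha\Cp(\iota A)}$, which is the probability that $\iota(\mathcal I^\alpha_{\rm Br})$ avoids $A$. Convergence of avoidance probabilities on finite unions of cubes implies convergence in law of random closed sets, see Chapter 1 of \cite{Mo}. All the sets under consideration contain $0$, and tightness upgrades the convergence to the Hausdorff distance.
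\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
\emph{The case $d\ge5$.} By Theorem \ref{T3}(i) and (\ref{after}), the time spent in $B(0,MN)$ before $\tau_N$, divided by $N^d$, converges in probability to $u_*\int_{[-M,M]^d}h^2\,dz$. For $M\ge M_0$, by (\ref{far}), the time spent outside $B(0,MN)$ by the finite excursions has conditional mean at most
\[
C\Theta\sum_{|x|\ge MN}g(x)^2\le C\big(N^{-2(d-2)}\Theta\big)M^{4-d}N^d.
\]
We obtain (\ref{t5}) from Lemma \ref{Theta} by letting $M\to\infty$.

\emph{The case $d=4$.} The time spent in $\{|x|\le M_0N\}$ is $O_P(N^4)$ by Theorem \ref{T3}(i). So is the time spent in $\{|x|\ge N^2\}$ by the finite excursions. Indeed, by (\ref{avoid}), they stay in $\{|x|\le rN^2\}$ with high probability when $r$ is large, and by (\ref{far}) their conditional mean time in $\{N^2\le|x|\le rN^2\}$ is at most $C\Theta\log r$.

Let $Y_i$ be the time spent by the $i$-th excursion in $\Lambda=\{M_0N\le|x|\le N^2\}$. By (\ref{far}), with expectations conditional on $\cF_\Gamma$,
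\[
\sum_iE[Y_i]=(1+o(1))\,\Theta\,(4c_4)^2\,2\pi^2\log N=(1+o(1))\,\frac{8\Theta}{\pi^2}\log N.
\]
For $x\in\Lambda$, again by (\ref{far}),
\[
\sum_{x'\in\Lambda}g^i(x,x')\le\frac C{g(x)}\sum_{x'\in\Lambda}g(x,x')g(x')\le C|x|^2\log\frac{eN^2}{|x|}\le CN^4.
\]
Hence $E[Y_i^2]\le CN^4E[Y_i]$, and the conditional variance of $\sum_iY_i$ is $O_P(N^8\log N)$. Since $8\Theta_*/\pi^2=u_*\Cp(K)^2/(2\pi^2)$, (\ref{t4}) follows from Chebyshev's inequality and (\ref{after}).

\emph{The case $d=3$.} Let $Y_i$ now be the duration of the $i$-th excursion. By (\ref{after}) and Theorem \ref{T3}(i), $\tau_N=\sum_iY_i+O_P(N^3)$. Fix $\zeta>0$ and let $\lambda=\zeta N^{-4}$. Let $g_U^\lambda(w,x)=\int_0^\infty e^{-\lambda t}P_w[X_t=x,\,t<T_U]\,dt$. Then
\begin{equation}\label{bi}
b_i:=1-E[e^{-\lambda Y_i}\mid\cF_\Gamma]=\lambda\sum_{x\in U}g_U^\lambda(w_i,x)\,\frac{k_i(x)}{k_i(w_i)}.
\end{equation}
We split this sum into four ranges, with the help of a small $\eps>0$.

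The terms with $|x|\le M_0N$, summed over $i$, contribute at most $\lambda\sum_{x\in U,\,|x|\le M_0N}m_\Gamma(x)$. By (\ref{kha}) and Theorems \ref{A} and \ref{T1}, this has $Q_N^1$-expectation at most $C\lambda N^3$, which tends to zero.

The terms with $M_0N<|x|\le\eps N^2$ contribute at most $C\zeta\eps\,\theta_iN^{-2}$ to $b_i$, by (\ref{far}).

For $|x|\ge N^2/\eps$ we have $k_i(x)\le C\eps N^{-2}e_\Gamma(y_i)$. The sum of $\lambda g_U^\lambda(w_i,x)$ over these $x$ is at most $P_{w_i}[T_{B(0,2RN)}<H_\Gamma]\le C(1-h_\Gamma(w_i))$. So these terms contribute at most $C\eps\,\theta_iN^{-2}$ to $b_i$.

In the remaining range $\eps N^2<|x|<N^2/\eps$, we show in the Appendix that, uniformly in $x$ and in the sites $w\in U$ adjacent to $\Gamma$,
\begin{equation}\label{res}
g_U^\lambda(w,x)=(1+o(1))\,(1-h_\Gamma(w))\,g(x)\,e^{-\sqrt{6\lambda}\,|x|}.
\end{equation}
By (\ref{far}) and $g(x)\sim3/(2\pi|x|)$, this range contributes to $b_i$
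\[
(1+o(1))\,\theta_iN^{-2}\,\frac{9\zeta}\pi\int_\eps^{1/\eps}e^{-\sqrt{6\zeta}\,r}\,dr.
\]
We let $N\to\infty$ and then $\eps\to0$. By Lemma \ref{Theta}, in probability, $\max_ib_i\to0$ and
\[
\sum_ib_i\longrightarrow\frac{9\Theta_*}\pi\sqrt{\zeta/6}=\varkappa\sqrt{2\zeta},\qquad\text{where }\varkappa=\frac{u_*\Cp(K)^2}{\sqrt{12}\,\pi}.
\]
The Laplace transform of $N^{-4}\sum_iY_i$ at $\zeta$ is the expectation of $\prod_i(1-b_i)$. It thus converges to $e^{-\varkappa\sqrt{2\zeta}}$, which is the Laplace transform of $\varkappa^2/\mathsf Z^2$. This proves (\ref{t3}).
\end{proof}

\begin{rem}
1) The last proof shows where the time before disconnection is spent. When $d\ge5$, almost all of it is spent at distances of order $N$. When $d=4$, it is shared evenly among the dyadic scales between $N$ and $N^2$. When $d=3$, all but a small fraction of it is taken by a bounded number of excursions of size comparable to $N^2$.

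2) Theorem \ref{T1} leaves open the true width of the layer around $NK$ that contains $\cC_N$, and Theorem \ref{T3} says nothing about the local picture on $N\partial K$. Both questions seem to require information on the near-critical behaviour of $\cV^u$. Is the width a power of $N$ when $K$ is smooth, and how is that power related to the correlation length exponent?
\end{rem}

\appendix
\section{Appendix}

We give here the proofs of Lemma \ref{ratio} and of (\ref{res}).

\begin{proof}[Proof of Lemma \ref{ratio}]
By the Harnack inequality, $v=v(x)(1+O(r/R))$ on $B(x,2r)$. For $w\in\partial_iB(x,2r)$, one has
\[
P_w[H_F<T_U]=h_F(w)+O((r/R)^{d-2}),\qquad1-h_F(w)\ge c.
\]
This proves the first claim on $\partial_iB(x,2r)$. Both $q$ and $1-h_F$ vanish on $F$ and are harmonic in $B(x,2r)\setminus F$. By the maximum principle, the first claim extends to all of $B(x,2r)$, with the same relative error. The second claim follows from $e_F(a)=\frac1{2d}\sum_{w\sim a}(1-h_F(w))$.
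\end{proof}

\begin{proof}[Proof of (\ref{res})]
Let $g^\lambda=g^\lambda_{\Z^3}$ and $\phi(x)=g(x)e^{-\sqrt{6\lambda}|x|}$. The local central limit theorem gives $g^\lambda(w',x)=(1+o(1))\phi(x)$, uniformly in $w'\in B(0,3RN)$ and in $\eps N^2<|x|<N^2/\eps$.

Let $\sigma$ be the exit time from $B(0,2RN)$, and let $w'$ be a possible value of $X_\sigma$. Then $1-h_\Gamma(w')\ge c$. Moreover $P_{w'}[N^3<H_\Gamma<\infty]\to0$ and $\lambda N^3\to0$. Therefore
\[
g_U^\lambda(w',x)=g^\lambda(w',x)-E_{w'}\big[e^{-\lambda H_\Gamma}g^\lambda(X_{H_\Gamma},x),\,H_\Gamma<\infty\big]=(1+o(1))(1-h_\Gamma(w'))\,\phi(x).
\]
For $w\in U$ adjacent to $\Gamma$, the strong Markov property at $\sigma$ then gives
\[
g_U^\lambda(w,x)=(1+o(1))\,\phi(x)\,E_w\big[e^{-\lambda\sigma}(1-h_\Gamma(X_\sigma)),\,\sigma<H_\Gamma\big].
\]
Without the factor $e^{-\lambda\sigma}$, the last expectation equals $1-h_\Gamma(w)$. Since $\Gamma$ is a box, this is at least $c/N$, by the gambler's ruin estimate. Removing the factor changes the expectation by at most $\lambda E_w[\sigma]\le C\zeta N^{-2}$, and (\ref{res}) follows.
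\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS} A. Asselah and B. Schapira. Extracting subsets maximizing capacity and folding of random walks. arXiv:2003.03073.
\bibitem{Bou} N. Bouchot. A confined random walk locally looks like tilted random interlacements. arXiv:2405.14329.
\bibitem{CN1} A. Chiarini and M. Nitzschner. Entropic repulsion for the Gaussian free field conditioned on disconnection by level-sets. \emph{Probab. Theory Related Fields} 177 (2020), 525--575.
\bibitem{CN2} A. Chiarini and M. Nitzschner. Entropic repulsion for the occupation-time field of random interlacements conditioned on disconnection. \emph{Ann. Probab.} 48 (2020), 1317--1351.
\bibitem{CN3} A. Chiarini and M. Nitzschner. Lower bounds for bulk deviations for the simple random walk on $\Z^d$, $d\ge3$. arXiv:2312.17074.
\bibitem{Cs} I. Csisz\'ar. Sanov property, generalized $I$-projection and a conditional limit theorem. \emph{Ann. Probab.} 12 (1984), 768--793.
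\bibitem{DV} M. D. Donsker and S. R. S. Varadhan. Asymptotic evaluation of certain Markov process expectations for large time, I. \emph{Comm. Pure Appl. Math.} 28 (1975), 1--47.
\bibitem{DGRST} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo and A. Teixeira. Phase transition for the vacant set of random walk and random interlacements. arXiv:2308.07919.
\bibitem{GRS} S. Goswami, P.-F. Rodriguez and Y. Shulzhenko. Strong local uniqueness for the vacant set of random interlacements. arXiv:2503.14497.
\bibitem{Gu} W. Gustin. Boxing inequalities. \emph{J. Math. Mech.} 9 (1960), 229--239.
\bibitem{JL} A. Jego and T. Lupu. Three-dimensional Brownian loop soup clusters. arXiv:2601.04840.
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{Li} X. Li. A lower bound for disconnection by simple random walk. \emph{Ann. Probab.} 45 (2017), 879--931. References are to the preprint of December 2014.
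\bibitem{Li2} X. Li. A short proof of the lower bound for disconnection by simple random walk. arXiv:2612.08989.
\bibitem{Mo} I. Molchanov. \emph{Theory of Random Sets}, second edition. Springer, 2017.
\bibitem{NS} M. Nitzschner and A.-S. Sznitman. Solidification of porous interfaces and disconnection. \emph{J. Eur. Math. Soc.} 22 (2020), 2629--2672.
\bibitem{Nu} E. Nummelin. A splitting technique for Harris recurrent Markov chains. \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978), 309--318.
\bibitem{Sz1} A.-S. Sznitman. Vacant set of random interlacements and percolation. \emph{Ann. of Math.} 171 (2010), 2039--2087.
\bibitem{Sz2} A.-S. Sznitman. On scaling limits and Brownian interlacements. \emph{Bull. Braz. Math. Soc.} 44 (2013), 555--592.
\bibitem{Sz3} A.-S. Sznitman. Disconnection, random walks, and random interlacements. \emph{Probab. Theory Related Fields} 167 (2017), 1--44.
\end{thebibliography}

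\end{document}
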